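\documentclass[preprint,1p]{elsarticle}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\jz}{\langle z\rangle}
\DeclareMathOperator{\im}{Im}

\begin{document}

\begin{frontmatter}
\title{Finite-time blow-up and its rate for the two-dimensional Zakharov system near the critical mass}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the planar Zakharov system for energy-class data whose mass is at most slightly larger than that of the ground state. No symmetry or decay is assumed. Every solution of negative energy is shown to blow up in finite time. For any value of the energy, a solution that blows up at a finite time $T$ does so at the self-similar rate $(T-t)^{-1}$, and it concentrates strictly more than the critical mass. The constants in the rate are found up to a factor that tends to one with the excess mass. The set of blow-up data is open. The proofs rest on a concavity inequality of Levine type and on an adiabatic invariant, and they use no numerical computation.
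\end{abstract}
\end{frontmatter}

\section{Introduction}
\noindent
The subject of this paper is the formation of singularities in the Cauchy problem
\begin{align}
& iu_t+\Delta u=nu,\qquad n_{tt}-\Delta n=\Delta|u|^2,\qquad x\in\R^2,\quad t>0,\label{zak}\\
& u(x,0)=u_0(x),\qquad n(x,0)=n_0(x),\qquad n_t(x,0)=-\nabla\cdot v_0(x).\label{ini}
\end{align}
Here $u$ is the complex envelope of a Langmuir wave and $n$ is the real fluctuation of the ion density \cite{zak}. We write the second equation as
\[
n_t=-\nabla\cdot v,\qquad v_t=-\nabla(n+|u|^2),
\]
with $v$ curl-free, so that $\|v\|=\|\Lambda^{-1}n_t\|$ for $\Lambda=(-\Delta)^{1/2}$. The energy space $X$ consists of the triples $(u,n,v)\in H^1\times L^2\times L^2$ with $v$ curl-free. The mass $\|u\|^2$ and the energy
\[
E=\int\mathfrak e\,dx,\qquad \mathfrak e=|\nabla u|^2+n|u|^2+\tfrac12n^2+\tfrac12|v|^2,
\]
are conserved. If $n_{tt}$ is dropped, (\ref{zak}) becomes the mass-critical cubic Schr\"odinger equation (NLS). Its ground state $Q$ is the positive radial $H^1$ solution of $\Delta Q-Q+Q^3=0$. We set
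\[
M=\int Q^2dx,\qquad \mu=\int|x|^2Q^4dx .
\]

The problem is locally well posed in $X$ \cite{bc,gtv}. Glangetas and Merle \cite{gm} proved that solutions with $\|u_0\|^2\le M$ are global and that blow-up concentrates at least the mass $M$. They also constructed self-similar blow-up solutions with mass arbitrarily close to $M$. Merle \cite{merle-rate} showed that every solution blowing up at time $T$ satisfies $\|\nabla u(t)\|\ge c/(T-t)$. In \cite{merle-virial} he showed that radial solutions with $E<0$ blow up in finite or infinite time. Negative energy is expected to force finite-time blow-up for general data, and the non-radial case is listed as open in \cite[Remark 2.2]{ccs}.

Two recent papers are closest to the present one. Liu \cite{liu} excluded infinite-time blow-up for radial data of negative energy, in dimensions two and three. (That paper also mentions unpublished notes of its author on negative energy near the critical mass, which we have not seen.) Ghoul, Liu and Masmoudi \cite{glm} proved that the small-parameter solutions of \cite{gm} are asymptotically stable under non-radial perturbations. Their data lie in a small neighborhood of an already concentrated self-similar solution. To our knowledge, no blow-up theorem for general non-radial data of negative energy, and no upper bound on the rate of a general blow-up solution, has been published, even near the critical mass.

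We settle both questions for all data in $X$ with $\|u_0\|^2<M+\alpha$, where $\alpha>0$ is a small constant.
\begin{itemize}
\item If $E<0$, the solution blows up in finite time (Theorem \ref{negative}).
\item The set of data that blow up in finite time is open, and the blow-up time is continuous on it (Theorem \ref{open}).
\item Every finite-time blow-up solution concentrates a mass of at least $M+g$, for some $g>0$, and
\[
\|\nabla u(t)\|\approx\sqrt{\frac{\mu M}{2g}}\,\frac1{T-t},\quad
\|n(t)\|\approx\sqrt{\frac{\mu M}{g}}\,\frac1{T-t},\quad
\|v(t)\|\approx\frac{\sqrt\mu}{T-t},
\]
up to factors that tend to $1$ as $\alpha\to0$ (Theorem \ref{rate}).
\end{itemize}
This is the range of masses covered by the theory of Merle and Rapha\"el for NLS \cite{mr1,mr2}. For NLS several rates occur and some blow-up solutions are unstable \cite{mrs}. We do not treat non-radial data of large mass, and we do not prove convergence to a self-similar profile.

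One step, in Lemma \ref{observe}, adapts a pairing from the work of Babaoglu, Erbay and Erkip \cite{bee} on the equations $u_{tt}-Lu_{xx}=B(g(u))_{xx}$, which have the same form as the equation for $n$. They apply $\Lambda^{-1}$, differentiate the pairing of $\Lambda^{-1}u$ with $\Lambda^{-1}u_t$, and use the energy identity to reach the concavity inequality of Levine \cite{levine}. Our main virial term has a similar form: it pairs $\Lambda^{-1}n_t$ with $\Lambda^{-1}$ of the dilation derivative of a modulated ground-state density. After several corrections, this pairing becomes a functional $Y$ for which $\exp\int Y\,dt$ satisfies Levine's inequality.

Other ingredients are also borrowed. The first correction is modelled on the virial identity of \cite{merle-virial}. Deducing near monotonicity of the scale from a local virial inequality is the strategy of \cite{mr1,mr2}. The elliptic response of $u$ to the density is used in \cite{ks,glm}, and the ground state of $-\Delta+n$ is used in \cite{glm}. The invariant of Section 6 comes from the integration by parts in Kato's adiabatic theorem \cite{kato}. The planar NLS theory and \cite{glm} rely on computer-assisted spectral properties. We avoid these by showing that $v$ controls the local part of the remainder (Lemma \ref{observe}).

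Section 2 contains the linear estimates. Section 3 recalls the local theory and decomposes the solution near $Q$. The functional $Y$ is built in Section 4, and blow-up and its stability are proved in Section 5. Section 6 determines the rate.

We write $\|\cdot\|$ for the $L^2$ norm, $\langle f,g\rangle=\int f\bar g$ and $(f,g)=\operatorname{Re}\langle f,g\rangle$. Further, $r=|z|$, $\jz=(1+r^2)^{1/2}$ and $\|f\|_*=\|\jz^{-3/2}f\|$. For a real vector field $A$, the Jacobian matrix is $A'$ and $D_A=A\cdot\nabla+\frac12\nabla\cdot A$. The operator $D_A$ is antisymmetric, and $[D_A,D_B]=D_{[A,B]}$ with $[A,B]=A\cdot\nabla B-B\cdot\nabla A$. The constants $c,C>0$ and those in $O(\cdot)$ are absolute unless a subscript or the text says otherwise.

\section{Estimates for the Linearized Operators}
\noindent
This section collects what we need about the operators
\[
L_0=-\Delta-Q^2,\qquad L=L_0+1,\qquad L_+=L-2Q^2 .
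\]
The following facts are classical \cite{w83,w85,kwong}. The function $Q$ is a decreasing Schwartz function with $\|\nabla Q\|^2=M$ and $\|Q^2\|^2=2M$. The inequality
\begin{equation}\label{gn}
\int|f|^4\le\frac2M\|f\|^2\|\nabla f\|^2
\end{equation}
is an equality only for multiples of translated dilates of $Q$. The operator $L$ is nonnegative with kernel $\mathbb CQ$. The operator $L_+$ is nonnegative on $Q^\perp$, and its kernel is spanned by $\partial_1Q,\partial_2Q$. Finally,
\begin{equation}\label{algebra}
L_+D_zQ=-2Q,\qquad L(zQ)=-2\nabla Q,\qquad L(r^2Q)=-4D_zQ .
\end{equation}

Let $\mathcal H$ be the space with norm $\|\nabla f\|+\|f\|_*$, and let $\mathcal H_0=\{f\in\mathcal H:\langle f,Q\rangle=0\}$. Truncation and logarithmic cut-offs show that $C_c^\infty$ is dense in $\mathcal H$. Hardy's inequality bounds $\|\jz^{-a}f\|$ by the norm of $\mathcal H$ for every $a>1$. Hence $\mathcal H$ embeds compactly in the space with norm $\|\cdot\|_*$, and $\|f\|_*\le C\|\nabla f\|$ on $\mathcal H_0$.

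The first lemma is proved by estimates of Bargmann type (compare \cite{seto}).
\begin{lemma}\label{gap}
For $f\in\mathcal H_0$ we have $(L_0f,f)=\|\nabla f\|^2-\|Qf\|^2\ge c\|\nabla f\|^2$. The only eigenvalue of $L_0$ is the simple eigenvalue $-1$.
\end{lemma}
\begin{proof}
A Gaussian in (\ref{gn}) gives $M<4\pi$, that is, $m_0:=\int_0^\infty Q^2r\,dr<2$. Multiply the equation of $Q$ by $r^4Q_r$ and by $r^3Q$, and integrate in $r$:
\[
\int_0^\infty(Q_r^2-2Q^2+Q^4)r^3dr=0,\qquad \int_0^\infty(Q_r^2+Q^2-Q^4)r^3dr=2m_0 .
\]
Since $Q$ decreases, $r^2Q^2\le2\int_0^rQ^2r'dr'$, and so $\int_0^\infty Q^4r^3dr\le m_0^2$. Subtracting the two identities gives $3\int_0^\infty Q^2r^3dr\le2m_0+2m_0^2<12$. As $\log r\le r^2/4$, we obtain
\[
\int_1^\infty Q^2\,r\log r\,dr<1,\qquad
\int_0^1Q^2\,r|\log r|\,dr\le(2m_0)^{1/2}\Big(\frac14\Big)^{1/2}<1,
\]
the second by the Cauchy--Schwarz inequality.

Let $f=\sum f_k(r)e^{ik\theta}\in\mathcal H$ with $f_0(1)=0$. Then
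\[
|f_0(r)|^2\le\log r\int_1^r|\partial_rf_0|^2r'dr',\qquad
|f_k|^2\le\frac12\int_0^\infty\Big(|\partial_rf_k|^2+\frac{|f_k|^2}{r^2}\Big)r\,dr\quad(k\ne0).
\]
The bounds above and $m_0<2$ therefore give $(L_0f,f)\ge c\|\nabla f\|^2$ for such $f$.

Given $f\in\mathcal H_0$, choose $a\in\mathbb C$ so that $f+aQ$ has mean zero on the unit circle. Since $L_0Q=-Q$,
\[
(L_0f,f)=M|a|^2+(L_0(f+aQ),f+aQ)\ge M|a|^2+c\|\nabla(f+aQ)\|^2 ,
\]
which proves the inequality. It excludes nonpositive eigenvalues on $Q^\perp$. By Kato's theorem, a bounded potential that is $o(1/r)$ has no positive eigenvalues \cite{rs}.
\end{proof}

For real $\eta\in L^2$, let $K\eta\in H^2\cap Q^\perp$ solve $LK\eta=Q\eta-M^{-1}(\eta,Q^2)Q$, and put $J\eta=\eta-2QK\eta$. The operator $J$ is symmetric, $I-J$ is compact, and $J$ maps Schwartz functions to Schwartz functions. Let $\Theta=\int_r^\infty Q^2r'dr'$, so that $\nabla\Theta=-zQ^2$. We shall impose the conditions
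\begin{equation}\label{orth}
(\eta,\Theta)=0,\qquad(\eta,zQ^2)=0 .
\end{equation}
They are transversal to dilations and translations, because
\begin{equation}\label{transversal}
(\nabla\cdot(zQ^2),\Theta)=\mu,\qquad(\partial_jQ^2,z_kQ^2)=-M\delta_{jk},
\end{equation}
and the mixed pairings vanish by parity.

\begin{lemma}\label{hessian}
If $\eta$ satisfies (\ref{orth}), then $(J\eta,\eta)\ge c\|\eta\|^2$.
\end{lemma}
\begin{proof}
With $\xi=K\eta$ we have $(Q\eta,\xi)=(L\xi,\xi)$. Hence
\begin{equation}\label{Jform}
(J\eta,\eta)=\|\eta\|^2-2(L\xi,\xi)=\|\eta-2Q\xi\|^2+2(L_+\xi,\xi)\ge0 .
\end{equation}
If this vanishes, then $L_+\xi\in\R Q$, so $\xi$ is a combination of $D_zQ$ and $\partial_jQ$. Then $\eta=2Q\xi$ is a combination of $\nabla\cdot(zQ^2)$ and $\partial_jQ^2$, and it is zero by (\ref{transversal}). Since $I-J$ is compact, strict positivity implies coercivity.
\end{proof}

\begin{lemma}\label{finite}
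Let $\kappa>0$.

(i) There are finitely many Schwartz functions $\chi_j\perp Q$ and real vector fields $\Phi_j\in C_c^\infty$ such that
\[
\|f\|_*^2\le\kappa\|\nabla f\|^2+\sum_j|\langle f,L_0\chi_j\rangle|^2,\qquad
\|K\eta\|_*^2\le\kappa\|\eta\|^2+\sum_j(J\eta,\nabla\cdot\Phi_j)^2
\]
for all $f\in\mathcal H_0$ and all $\eta$ satisfying (\ref{orth}).

(ii) For each Schwartz function $\chi\perp Q$ there is $\tau_0>0$ such that
\[
\frac1{\tau_0}\int_0^{\tau_0}|\langle f,e^{i\tau L}L_0\chi\rangle|^2d\tau\le\kappa\|\nabla f\|^2\qquad\text{for all }f\in H^1\cap Q^\perp .
\]
\end{lemma}
\begin{proof}
(i) Let $S$ be a compact operator on a separable Hilbert space, and consider a linear family of continuous functionals that separates points. The representing vectors are dense. So $\|S(I-P)\|$ is as small as we wish for the orthogonal projection $P$ onto the span of finitely many of them. This gives both inequalities once we know that the two families separate points.

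If $f\in\mathcal H_0$ annihilates every $L_0\chi$ with $\chi\perp Q$, it also annihilates $L_0Q=-Q$. Thus $L_0f=0$, and $f=0$ by Lemma \ref{gap}. If $\nabla J\eta=0$, then $J\eta=0$, and $\eta=0$ by Lemma \ref{hessian}.

(ii) On $Q^\perp$ put $g_\tau=e^{i\tau L}L_0^{1/2}\chi$. The integrand is $|\langle L_0^{1/2}f,g_\tau\rangle|^2$, and $\|L_0^{1/2}f\|\le\|\nabla f\|$. The operator $\tau_0^{-1}\int_0^{\tau_0}\langle\cdot,g_\tau\rangle g_\tau\,d\tau$ has squared Hilbert--Schmidt norm
\[
\tau_0^{-2}\int_0^{\tau_0}\!\!\int_0^{\tau_0}|\langle g_\tau,g_{\tau'}\rangle|^2d\tau\,d\tau'.
\]
The spectral measure of $g_0$ has no atoms by Lemma \ref{gap}. Hence this quantity tends to zero as $\tau_0\to\infty$, by Wiener's theorem \cite{rs}.
\end{proof}

\section{Local Existence and Modulation for the Nonlinear Problem}
\noindent
Here we recall the local theory and derive the equations for the deviation of a solution from the ground state.
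\begin{theorem}[\cite{bc,gtv}]\label{local}
Data in $X$ generate a maximal solution in $C([0,T),X)$, unique in the Bourgain-space class, which conserves mass and energy. If $T<\infty$, its norm in $X$ tends to infinity as $t\to T$. For $T'<T$, nearby data generate solutions on $[0,T']$, and these depend continuously on the data in $C([0,T'],X)$. Data in $H^{k+1}\times H^k\times H^k$, $k\in\mathbb N$, keep this regularity on $[0,T)$.
\end{theorem}
We differentiate functionals along smooth solutions only. After the cancellations shown below, each derivative is a continuous function of the state in $X$. By approximation, the functionals are then $C^1$ along every solution and obey the same formulas.

Let $\mathcal T_\delta$ be the set of states in $X$ of the form
\begin{equation}\label{decomp}
u=\frac{e^{i\gamma}}\la(Q+\ve)(z),\quad n=\frac1{\la^2}(-Q^2+\eta)(z),\quad v=\frac1{\la^2}w(z),\quad z=\frac{x-y}\la ,
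\end{equation}
where $\ve=\ve_1+i\ve_2$, $(\ve_2,Q)=0$, $\eta$ satisfies (\ref{orth}), and $\|\ve\|_{H^1}+\|\eta\|+\|w\|<\delta$.

\begin{lemma}\label{tube}
Let $\delta$ be small. Then $\mathcal T_\delta$ is open. The parameters $(\la,y,e^{i\gamma})$ are unique, continuous on $\mathcal T_\delta$, and $C^1$ along solutions. There is $\alpha>0$ such that every state with $0<\|u\|^2<M+\alpha$ and $E\le\alpha\|\nabla u\|^2$ belongs to $\mathcal T_\delta$.
\end{lemma}
\begin{proof}
The first assertions follow from (\ref{transversal}) and the implicit function theorem, since the conditions test $u$ and $n$ against Schwartz functions. For the last one, rescale as in (\ref{decomp}) so that $\|\nabla u\|^2=M$, and write
\begin{equation}\label{square}
E=\Big(\|\nabla u\|^2-\frac12\int|u|^4\Big)+\frac12\|n+|u|^2\|^2+\frac12\|v\|^2 .
\end{equation}
By (\ref{gn}), all three terms are $O(\alpha)$. A sequence with $\|\nabla u_k\|^2=M$, $\limsup\|u_k\|^2\le M$ and $\int|u_k|^4\to2M$ converges to $Q$ in $H^1$ up to phases and translations (see \cite{mr2}). So the state is close to $(Q,-Q^2,0)$ modulo these symmetries when $\alpha$ is small, and the implicit function theorem applies.
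\end{proof}

Three small constants will be chosen in this order: $\sigma$ (in Section 4), then $\delta$, then $\alpha$ as in Lemma \ref{tube}.

For a solution in $\mathcal T_\delta$ put $ds=\la^{-2}dt$ and
\[
b=\la_tz+y_t,\quad \omega=\gamma_s-1,\quad \varrho=2Q\ve_1+|\ve|^2,\quad \tilde w=w+\la_tzQ^2,\quad q=(\ve_1,Q).
\]
The system and the energy become
\begin{align}
i\ve_s&=G:=L\ve+(\eta+\omega)(Q+\ve)+i\la D_b(Q+\ve),\label{eq-e}\\
\eta_s&=-\la\nabla\cdot(w+bQ^2-b\eta)=-\la\nabla\cdot(\tilde w+y_tQ^2-b\eta),\label{eq-n}\\
w_s&=-\la\nabla(\eta+\varrho)+\la(b\cdot\nabla+2\la_t)w,\label{eq-w}\\
\la^2E&=-2q+(L_0\ve,\ve)+(\eta,\varrho)+\tfrac12\|\eta\|^2+\tfrac12\|w\|^2.\label{energy}
\end{align}
We measure the deviation by
\[
p^2=\|\nabla\ve\|^2+\|\ve\|_*^2+\|\eta\|^2,\qquad N^2=p^2+\|w\|^2,\qquad d=\|\tilde w\|+\la\|w\|,
\]
and negligible terms by
\[
\cR=\delta(N^2+\la^2|E|).
\]
By (\ref{gn}), $\||\ve|^2\|\le C\delta N$. So (\ref{energy}) gives $|q|\le C(N^2+\la^2|E|)$. Since also $|q|\le CN\le C\delta$, we have $N^3+|q|N+q^2\le C\cR$.

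Differentiating (\ref{orth}) shows that $(\tilde w,zQ^2)$ and $(\tilde w,\nabla(z_kQ^2))+M(y_k)_t$ are $O((|\la_t|+|y_t|)\|\eta\|)$. It follows that
\begin{equation}\label{mod}
\begin{gathered}
|\la_t|+|y_t|\le C\|w\|,\qquad |y_t|\le C(\|\tilde w\|+N^2),\\
(w,zQ^2)=-\mu\la_t+O(N^2),\qquad\|w\|^2=\mu\la_t^2+\|\tilde w\|^2+O(N^3).
\end{gathered}
\end{equation}
If $\la\le8$, then $d\le C\|w\|$. In that case the relation $(G,Q)=0$, which comes from $(\ve_2,Q)=0$, also gives $|\omega|\le Cp$.

\section{A Concavity Inequality}
\noindent
Throughout this section the solution lies in $\mathcal T_\delta$, $\la\le8$, and $\sigma>0$ is small. The functional $Y$ will have three parts. The first is a virial with a slowly varying cut-off.

\begin{lemma}\label{field}
There is a vector field $A\in C_c^\infty$ such that $B=z-A$ and $h=\nabla\cdot B$ satisfy
\[
B'\ge\tfrac\sigma2I,\quad |B'-\tfrac h2I|\le\sigma,\quad h\le3,\quad |B|+h\le C\sigma\jz^2,\quad\Delta h\le C\sigma\jz^{-3}.
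\]
\end{lemma}
\begin{proof}
Define $R$ by $\sigma(2+\log R^2)=2$, and put
\[
h_0=\sigma\Big(2+\log\frac{1+r^2}{1+r^2/R^2}\Big),\qquad B_0=k(r)z,\qquad k=r^{-2}\int_0^rh_0\,r'dr'.
\]
Then $\nabla\cdot B_0=h_0$ increases from $2\sigma$ to $2$, $r\partial_rh_0\le2\sigma$, and $\Delta h_0\le4\sigma\jz^{-4}$. The eigenvalues of $B_0'$ are $k$ and $h_0-k$. We have $k\ge\sigma$, and an integration by parts gives $0\le h_0/2-k\le\sigma/2$. The derivatives of order $j$ of $z-B_0$ are $O_\sigma(r^{-1-j}\log r)$ at infinity. So we obtain $A$ by cutting off $z-B_0$ radially at a large enough radius.
\end{proof}

Define
\begin{align*}
\mathcal V&=-2(\ve_2,D_zQ)+\im\int\bar\ve\,A\cdot\nabla\ve+\la^{-1}(A\eta-zQ^2,w),\\
\Pi&=-2\la(\ve_2,\nabla Q)-\int Q^2w .
\end{align*}
\begin{lemma}\label{virial}
$\mathcal V_s\le2\la^2E-\|w\|^2-\frac\sigma4p^2-y_t\cdot\Pi+C\sigma(\|\ve\|_*^2+d\|w\|)+C_\sigma\cR$.
\end{lemma}
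\begin{proof}
The derivative of the first two terms of $\mathcal V$ is $2(G,F)$, where $F=D_zQ+D_A\ve$. By (\ref{algebra}), the identities $2QD_zQ=\nabla\cdot(zQ^2)$ and $[b,z]=y_t$, and integration by parts,
\begin{align*}
2(L\ve,F)&=-4q+(2Q\ve_1,\nabla\cdot(zQ^2))+2(A'\nabla\ve,\nabla\ve)\\
&\qquad+\int(\tfrac12\Delta h+A\cdot\nabla Q^2)|\ve|^2,\\
2((\eta+\omega)(Q+\ve),F)&=(\eta,\nabla\cdot(zQ^2+A\varrho))+2\int(\eta+\omega)\ve_1D_BQ,\\
2(i\la D_b(Q+\ve),F)&=2\la(\ve_2,\;y_t\cdot\nabla Q+D_BD_bQ+D_{[b,A]}\ve_1).
\end{align*}
For curl-free $w$ and a vector field $a$ we have
\begin{equation}\label{curlfree}
(a\cdot w,\nabla\cdot w)=\big((\tfrac12(\nabla\cdot a)I-a')w,w\big).
\end{equation}
Using this, (\ref{eq-n}), (\ref{eq-w}) and $(\la^{-1})_s=-\la_t$, we find that the derivative of the last term of $\mathcal V$ is
\[
\tfrac12\int(2-h)\eta^2-(\eta,A\cdot\nabla\varrho)-(\eta+\varrho,\nabla\cdot(zQ^2))+y_t\cdot\int Q^2w+\mathcal W-(\eta w,[b,A]),
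\]
where
\[
\mathcal W=\big((\tfrac h2I-B')w,w\big)+(B\cdot w,\nabla\cdot(bQ^2)).
\]
The two terms containing $[b,A]$ are $O_\sigma(N^3)$. We add the four expressions and eliminate $q$ by (\ref{energy}):
\begin{align*}
\mathcal V_s={}&2\la^2E-\|w\|^2-y_t\cdot\Pi-2(B'\nabla\ve,\nabla\ve)-\tfrac12\int h\eta^2+\mathcal W+O_\sigma(N^3)\\
&-\int h\eta\varrho+\int(\tfrac12\Delta h-B\cdot\nabla Q^2)|\ve|^2+2\int(\eta+\omega)\ve_1D_BQ+2\la(\ve_2,D_BD_bQ).
\end{align*}
By Lemma \ref{field}, the fourth and fifth terms together are at most $-\frac\sigma2(p^2-\|\ve\|_*^2)$, and the second line is at most $C\sigma(p+d)\|\ve\|_*+C\delta N^2$.

The expression $\mathcal W$ is a quadratic form in $(w,\la_t,y_t)$ of norm $O(\sigma)$. By (\ref{curlfree}) it vanishes when $\tilde w=0$ and $y_t=0$. Hence (\ref{mod}) gives $|\mathcal W|\le C\sigma\|w\|(d+N^2)$. Young's inequality and $d^2\le Cd\|w\|$ finish the proof.
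\end{proof}

The second part of $Y$ removes the term $y_t\cdot\Pi$, which is absent for radial data.
\begin{lemma}\label{center}
There is a functional $\mathcal C=O_\sigma(N^2/\la)$ such that
\[
\mathcal C_s\le y_t\cdot\Pi+C\sigma(\|\ve\|_*^2+d\|w\|)+C_\sigma\cR .
\]
\end{lemma}
\begin{proof}
Since $L\nabla Q=2Q^2\nabla Q$, both $-2(\ve_2,\nabla Q)_s$ and $\la^{-1}(\int Q^2w)_s$ are equal to $(\eta+2Q\ve_1,\nabla Q^2)+O(N^2)$. Therefore $\Pi_s=O(\la N^2)$.

Let $\mathbb P$ be the orthogonal projection onto curl-free fields, and let $\mathbf e_1,\mathbf e_2$ be the standard basis. Choose $\psi_k\in C_c^\infty$ with $\|\nabla\psi_k-\mathbb P(Q^2\mathbf e_k)\|\le\sigma$, and put $\psi=(\psi_1,\psi_2)$. Plancherel's theorem gives $(Q^2\mathbf e_j,\mathbb P(Q^2\mathbf e_k))=M\delta_{jk}$. The field $\tilde w$ is curl-free, and $\int Q^2\tilde w=\int Q^2w$. So (\ref{eq-n}), (\ref{eq-e}) and (\ref{algebra}) yield
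\begin{align*}
\la^{-1}(\eta,\psi)_s&=\int Q^2w+My_t+O(\sigma\|w\|)+O_\sigma(N^2),\\
(\ve_1,zQ)_s&=-2(\ve_2,\nabla Q)-\tfrac12\la My_t+O(N^2).
\end{align*}
Put $M_\la=M(1+\la^2/2)$ and
\[
\mathcal C=M_\la^{-1}\big(\la^{-1}(\eta,\psi)-\la(\ve_1,zQ)\big)\cdot\Pi .
\]
Then
\[
\mathcal C_s=y_t\cdot\Pi-M_\la^{-1}|\Pi|^2+O(\sigma\|w\||\Pi|)+O_\sigma(N^3).
\]
It remains to note that $|\Pi|\le C(\la\|\ve\|_*+\|\tilde w\|)$, so that $\|w\||\Pi|\le Cd(\|\ve\|_*+\|w\|)$.
\end{proof}

The third part controls $\|\ve\|_*$ by $w$. The constant in this estimate may be large, because the estimate will be multiplied by $\sigma$. Put
\[
\zeta=\ve-M^{-1}qQ+K\eta .
\]
Then $\langle\zeta,Q\rangle=0$ and $\|\nabla\zeta\|+\|\zeta\|_*\le Cp$.
\begin{lemma}\label{observe}
For each $\kappa>0$ there is a functional $\mathcal B=O_\kappa(N^2/\la)$, independent of $\sigma$, such that
\[
\mathcal B_s\le-\|\ve\|_*^2+\kappa p^2+C_\kappa(d\|w\|+\cR).
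\]
\end{lemma}
\begin{proof}
In this proof the constants may depend on the test functions. Let $\Phi\in C_c^\infty$ be a real vector field and $\ell=(J\eta,\nabla\cdot\Phi)$. By (\ref{eq-n}) and (\ref{mod}), $\ell_s=O(\la(d+N^2))$. Since $\eta+2Q\ve_1=J\eta+2Q\operatorname{Re}\zeta+2M^{-1}qQ^2$, equation (\ref{eq-w}) gives
\[
(\la^{-1}(w,\Phi))_s=\ell+O(\|\zeta\|_*+|q|+N^2).
\]
So the product of position and velocity, which is a finite-rank form of the pairing used in \cite{bee}, satisfies
\[
\big(-2\la^{-1}(w,\Phi)\,\ell\big)_s\le-\ell^2+C(\|\zeta\|_*^2+d\|w\|+\cR).
\]
We sum this over the fields of Lemma \ref{finite}(i). For any $\kappa_1>0$ we get a functional $\mathcal B_1$ and a constant $C_1$ with
\begin{equation}\label{B1}
(\mathcal B_1)_s\le-\|K\eta\|_*^2+\kappa_1p^2+C_1(\|\zeta\|_*^2+d\|w\|+\cR).
\end{equation}

Next let $\varphi\perp Q$ be a Schwartz function. Then $\langle Q\eta,\varphi\rangle=\langle K\eta,L\varphi\rangle$, and $\langle K\eta,\varphi\rangle_s=\langle\eta_s,QL^{-1}\varphi\rangle=O(\la\|w\|)$. By (\ref{eq-e}),
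\[
\langle\zeta,\varphi\rangle_s=\langle\zeta,iL\varphi\rangle+O(d+N^2).
\]
The group $e^{i\tau L}$ preserves $Q^\perp$ and the Schwartz class, with locally uniform bounds. With $\chi$ and $\tau_0$ as in Lemma \ref{finite}(ii), the function $Z(s,\tau)=|\langle\zeta,e^{i\tau L}L_0\chi\rangle|^2$ thus satisfies $Z_s=Z_\tau+O(p(d+N^2))$ for $0\le\tau\le\tau_0$. Hence
\[
\partial_s\int_0^{\tau_0}\Big(1-\frac\tau{\tau_0}\Big)Z\,d\tau=-|\langle\zeta,L_0\chi\rangle|^2+\frac1{\tau_0}\int_0^{\tau_0}Z\,d\tau+O(p(d+N^2)).
\]
We sum this over the $\chi_j$ of Lemma \ref{finite}(i), taking the constant in Lemma \ref{finite}(ii) small in terms of their number, and apply Young's inequality. For any $\kappa_2>0$ we get a functional $\mathcal B_2$ and a constant $C_2$ with
\begin{equation}\label{B2}
(\mathcal B_2)_s\le-\|\zeta\|_*^2+\kappa_2p^2+C_2(d\|w\|+\cR).
\end{equation}

Finally, $\|\ve\|_*^2\le3\|\zeta\|_*^2+3\|K\eta\|_*^2+C\cR$. By (\ref{B1}) and (\ref{B2}), we may take $\mathcal B=3\mathcal B_1+3(C_1+1)\mathcal B_2$ with $\kappa_1=\kappa/6$ and $\kappa_2=\kappa/(6C_1+6)$.
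\end{proof}

\begin{theorem}\label{main}
If $\sigma$ and then $\delta$ are small, there is a continuous functional $Y$ on $\mathcal T_\delta$ such that, whenever $\la\le8$,
\begin{align}
Y&=-\mu\la_t/\la+2(\ve_2,D_zQ)+O_\sigma(N^2/\la),\label{Yform}\\
Y_s&\ge-2\la^2E+\|w\|^2+\tfrac\sigma8p^2-C\sigma d\|w\|-C_\sigma\cR.\label{fine}
\end{align}
In particular,
\begin{equation}\label{rough}
|Y|\le C\frac N\la,\qquad Y_t\ge\frac\sigma{16}\frac{N^2}{\la^2}-2E-|E|.
\end{equation}
\end{theorem}
\begin{proof}
Let $C_0$ be the sum of the absolute constants $C$ in Lemmas \ref{virial} and \ref{center}. Take $\kappa=1/(8C_0)$ in Lemma \ref{observe}, and set $Y=-\mathcal V-\mathcal C-C_0\sigma\mathcal B$. The three lemmas give (\ref{fine}), and (\ref{mod}) gives (\ref{Yform}). For (\ref{rough}), choose $\sigma$ so that $C\sigma d\le\|w\|/2$, and then $\delta$ so that $C_\sigma\delta\le\sigma/16$.
\end{proof}

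\section{Blow-up in Finite Time}
\noindent
From now on $\|u_0\|^2<M+\alpha$. Theorem \ref{main} applies only while $\la\le8$, so we first show that the sign of $Y$ determines the direction in which $\la$ can move.

\begin{lemma}\label{monotone}
Suppose that on $[t_1,t_2]$ the solution lies in $\mathcal T_\delta$, $\la\le8$ and $Y_s\ge\frac\sigma{32}N^2$. If $Y\ge0$ on this interval, then $\la(t_2)\le\frac32\la(t_1)$. If $Y\le0$ on it, then $\la(t_2)\ge\frac23\la(t_1)$.
\end{lemma}
\begin{proof}
Let $W=(\ve_1,r^2Q)$ and $k=\la^2/(\mu+\frac12\|rQ\|^2\la^2)$. By (\ref{eq-e}) and (\ref{algebra}),
\[
W_s=-4(\ve_2,D_zQ)-\|rQ\|^2\la\la_t+O(N^2).
\]
Since $(\log\la)_s=\la\la_t$ and $k_s=O(\la^3N)$, formula (\ref{Yform}) becomes
\[
(\log\la+\tfrac12kW)_s+kY=O_\sigma(\la N^2).
\]
By assumption, $\frac\sigma{32}\la N^2\le\la Y_s=(\la Y)_s-\la^2\la_tY$, and $\la^2|\la_t|\le C\delta k$. So for small $\delta$,
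\[
\big|(\log\la+\tfrac12kW)_s+kY\big|\le C_\sigma(\la Y)_s+\tfrac12k|Y| .
\]
Both assertions follow by integration, because $kW$ and $\la Y$ are $O(\delta)$.
\end{proof}

\begin{lemma}\label{criterion}
There are $C_*,\nu>0$, depending only on $\sigma$, with the following property. If at some time $t_0$ the solution lies in $\mathcal T_\delta$ and
\begin{equation}\label{crit}
\la<5,\qquad\la^2E<\alpha M/8,\qquad Y>C_*\max(E,0)^{1/2},
\end{equation}
then $T\le t_0+1/(\nu Y(t_0))$.
\end{lemma}
\begin{proof}
Let $[t_0,t_1)$ be the largest interval on which the solution lies in $\mathcal T_\delta$, $\la<8$ and $Y>C_*\max(E,0)^{1/2}$. If $C_*$ is large, (\ref{rough}) gives
\[
Y_t\ge\frac\sigma{32}\frac{N^2}{\la^2}\ge\nu Y^2\qquad\text{on }[t_0,t_1).
\]
Thus $Y$ increases there, and $\la\le\frac32\la(t_0)$ by Lemma \ref{monotone}. As $\la^2\|\nabla u\|^2\ge M/2$, we also have $E\le\alpha\|\nabla u\|^2$. If $t_1<T$, these bounds and Lemma \ref{tube} would extend the interval. Hence $t_1=T$.

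The function $H(t)=\exp\int_{t_0}^tY$ therefore satisfies Levine's inequality
\[
HH''-(1+\nu)(H')^2=H^2(Y_t-\nu Y^2)\ge0\qquad\text{on }[t_0,T).
\]
So $H^{-\nu}$ is positive and concave on $[t_0,T)$. Its value at $t_0$ is $1$ and its slope there is $-\nu Y(t_0)$, which gives the bound on $T$.
\end{proof}

Large values of $\la$ need a separate argument.
\begin{lemma}\label{large}
If $E<0$ and $T=\infty$, then $\la(t)<2$ for arbitrarily large $t$.
\end{lemma}
\begin{proof}
By Lemma \ref{tube} the solution always lies in $\mathcal T_\delta$, and $\la$ is bounded above by (\ref{energy}). Suppose that $\la\ge2$ for $t\ge t_0$. For these times the solution is bounded in $X$ and $\|n\|^2\le M$. Moreover, there is $R_0\ge1$ such that, for all $R\ge R_0$, the mass of $u$ is $M+O(\delta)$ in the disc $|x-y|<R/8$ and $O(\delta^2)$ outside it.

Fix a smooth radial vector field $\Psi$ with $\Psi(x)=x$ for $|x|\le1$ and $\Psi=0$ for $|x|\ge2$. Put $a=R\Psi((x-\bar x)/R)$. We choose the center $\bar x(t)$ so that $\int a|u|^2=0$. This is possible because $\mathsf G=\int a'|u|^2=MI+O(\delta)$ when $|\bar x-y|\le R/2$. Indeed, $\bar x\mapsto\bar x+M^{-1}\int a|u|^2$ is then a contraction of this disc into the disc $|\bar x-y|<R/4$. The fixed point is $C^1$ in $t$. With $j=\im\bar u\nabla u$, the equation $\partial_t|u|^2=-2\nabla\cdot j$ gives $\mathsf G\bar x_t=2\int a'j$.

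Let $I_R=\int a\cdot(j+nv)$. The local virial identity of \cite{merle-virial}, which follows from (\ref{zak}) and (\ref{curlfree}), takes the following form for a moving center:
\begin{align*}
\frac{dI_R}{dt}={}&2(a'\nabla u,\nabla u)+(a'v,v)+\int(\nabla\cdot a)\big(n|u|^2+\tfrac12n^2-\tfrac12|v|^2\big)\\
&-\tfrac12\int|u|^2\Delta(\nabla\cdot a)-\bar x_t\cdot\int a'(j+nv).
\end{align*}
Let $\mathcal D$ be the disc $|x-y|<R/2$. Let $\mathcal E_R$ be the integral of $|\nabla u|^2+|u|^4+n^2+|v|^2$ over the annulus $R/2<|x-y|<3R$. We have $a'=I$ on $\mathcal D$ and $a=0$ for $|x-y|\ge3R$. So the first line equals $\int_{\mathcal D}(2\mathfrak e-|v|^2)+O(\mathcal E_R)$, and the next term is $O(R^{-2})$. Since $\mathsf G\ge\frac M2I$ and $\|n\|^2\le M$, the last term is
\[
-\tfrac12\mathsf G\bar x_t\cdot\bar x_t-\bar x_t\cdot\int a'nv\le\frac1M\Big|\int a'nv\Big|^2\le\int_{\mathcal D}|v|^2+C\mathcal E_R .
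\]
The mass outside $\mathcal D$ is small. The Gagliardo--Nirenberg inequality in the exterior of a disc therefore gives
\[
\int_{\mathcal D^c}\mathfrak e\ge\int_{\mathcal D^c}\big(|\nabla u|^2-\tfrac12|u|^4\big)\ge-CR^{-2}.
\]
Altogether, $dI_R/dt\le2E+C(\mathcal E_R+R^{-2})$.

Now add these inequalities for $R=6^kR_0$, $k=1,\dots,k_0$. The annuli are disjoint, so $\frac d{dt}\sum I_R\le2k_0E+C$, which is at most $-1$ for large $k_0$. But each $I_R$ is bounded in time, a contradiction.
\end{proof}

\begin{theorem}\label{negative}
There is $\alpha>0$ such that every solution of (\ref{zak})--(\ref{ini}) with data in $X$, $\|u_0\|^2<M+\alpha$ and $E<0$ blows up in finite time, both forward and backward.
\end{theorem}
\begin{proof}
Suppose that $T=\infty$. The solution stays in $\mathcal T_\delta$, and by Lemma \ref{criterion} we have $Y\le0$ whenever $\la\le4$. If $\la\le4$ held for all large $t$, then (\ref{rough}) would give $Y_t\ge|E|$, and $Y$ would become positive. So $\la>4$ at some time. By Lemma \ref{large} there is then an interval $[t_1,t_2]$ on which $\la\le4$, with $\la(t_1)=4$ and $\la(t_2)<2$. On this interval $Y\le0$, so Lemma \ref{monotone} gives $\la(t_2)\ge8/3$, a contradiction. For negative times use the symmetry $(u,n,v)(t)\mapsto(\bar u,n,-v)(-t)$.
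\end{proof}

\begin{theorem}\label{open}
The set of data in $X$ with $\|u_0\|^2<M+\alpha$ and $T<\infty$ is open, and $T$ is continuous on it.
\end{theorem}
\begin{proof}
Let $T<\infty$. By Theorem \ref{local}, (\ref{square}) and (\ref{gn}), $\|\nabla u(t)\|\to\infty$ as $t\to T$. So the solution lies in $\mathcal T_\delta$ for $t$ near $T$, and $\la\to0$. Since $|(\log\la)_t|\le CN/\la$, the integral $\int^TN^2\la^{-2}dt$ diverges. By (\ref{rough}),
\begin{equation}\label{limits}
\la(t)\to0\quad\text{and}\quad Y(t)\to+\infty\qquad\text{as }t\to T .
\end{equation}
Thus (\ref{crit}) holds at every $t_0$ near $T$. These conditions are open. By Theorem \ref{local} and Lemma \ref{criterion}, the lifespan of all nearby data lies between $t_0$ and $t_0+2/(\nu Y(t_0))$. Both numbers tend to $T$ as $t_0\to T$.
\end{proof}

\section{The Blow-up Rate for Arbitrary Energy}
\noindent
The size of $\la_t$ is governed by $N$, so an upper bound on the rate requires that $N$ does not tend to zero. We prove this by following the mass carried by the ground state of $-\Delta+n(t)$. Let $\mathsf P(t)$ be the projection onto this state, and put $m(t)=\|\mathsf Pu\|^2$.

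\begin{lemma}\label{adiabatic}
For a solution in $\mathcal T_\delta$ with $\la\le1$,
\begin{equation}\label{mass}
m-M+\la^2E=(L_0\zeta,\zeta)+\tfrac12(J\eta,\eta)+\tfrac12\|w\|^2+O(\cR).
\end{equation}
Moreover, there is a functional $\mathcal M=m+O(\la N^2)$ with $|\mathcal M_t|\le CN^2$.
\end{lemma}
\begin{proof}
The change of variables in (\ref{decomp}) turns $-\Delta+n$ into $\la^{-2}(L_0+\eta)$. By Lemma \ref{gap}, the circle $|\tau+1|=1/2$ lies in the resolvent set of $L_0$. On this circle $(L_0-\tau)^{-1}$ is bounded from $H^{-1}$ to $H^1$. Commuting with the weights shows that it is also bounded from $\jz^kL^2$ to $\jz^kH^2$ for $k=0,\pm2$. Multiplication by $\eta$ has norm $O(\|\eta\|)$ in the opposite directions. By a Neumann series, $(L_0+\eta-\tau)^{-1}$ has the same bounds and is analytic in $\eta$.

Hence $L_0+\eta$ has one simple eigenvalue $-\Omega=-1+O(\|\eta\|)$ inside the circle, and this is its lowest eigenvalue. The projection and the reduced resolvent
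\begin{equation}\label{contour}
P=-\frac1{2\pi i}\oint(L_0+\eta-\tau)^{-1}d\tau,\qquad
S=\frac1{2\pi i}\oint(L_0+\eta-\tau)^{-1}\frac{d\tau}{\tau+\Omega}
\end{equation}
inherit these bounds. With $\xi=K\eta$, the eigenfunction is $Q-\tilde\xi$, where $\tilde\xi\perp Q$ is real and $\tilde\xi=\xi+O(\|\eta\|^2)$ in $\jz^{-2}H^2$. Therefore
\[
m=\frac{|M+q-\langle\ve,\tilde\xi\rangle|^2}{M+\|\tilde\xi\|^2}=M+2q-2(\ve_1,\xi)-\|\xi\|^2+O(\cR).
\]
We add (\ref{energy}), and use $(Q\eta,\ve_1)=(L\xi,\ve_1)+O(\cR)$ and $L=L_0+1$. This gives
\[
m-M+\la^2E=(L_0(\ve+\xi),\ve+\xi)-(L\xi,\xi)+\tfrac12\|\eta\|^2+\tfrac12\|w\|^2+O(\cR).
\]
Now (\ref{mass}) follows from (\ref{Jform}) and the definition of $\zeta$.

Let $\mathsf S$ be the reduced resolvent of $-\Delta+n$ at its lowest eigenvalue. It corresponds to $\la^2S$. Define
\[
\mathcal M=m-2\im\int n_t\,\overline{\mathsf Pu}\;\mathsf S^2u\,dx .
\]
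Since $u_t=-i(-\Delta+n)u$ and $\mathsf P_t=-\mathsf Sn_t\mathsf P-\mathsf Pn_t\mathsf S$, we have
\[
m_t=-2\operatorname{Re}\int n_t\,\overline{\mathsf Pu}\;\mathsf Su\,dx,\qquad
\overline{\mathsf Pu_t}\;\mathsf S^2u+\overline{\mathsf Pu}\;\mathsf S^2u_t=-i\,\overline{\mathsf Pu}\;\mathsf Su .
\]
So in $\mathcal M_t$ the terms containing $u_t$ cancel $m_t$. In the remaining terms we use $n_{tt}=\Delta(n+|u|^2)$ and rescale at a fixed time. With $U=Q+\ve$, we get
\begin{align*}
\mathcal M-m&=-2\la\im\int w\cdot\nabla(\overline{PU}\,S^2U),\\
\mathcal M_t&=-2\im\int\Big[(\eta+\varrho)\Delta(\overline{PU}\,S^2U)
+w\cdot\nabla\big(\overline{\dot PU}\,S^2U+\overline{PU}\,(\dot SS+S\dot S)U\big)\Big].
\end{align*}
Here the dot is the derivative with respect to $\eta$ in the direction $-\nabla\cdot w$. No power of $\la$ is left in the second formula, because $n_t$, $n_{tt}$, $\mathsf P_t$, $\mathsf S$ and $\mathsf S_t$ carry the factors $\la^{-3}$, $\la^{-4}$, $\la^{-1}$, $\la^2$ and $\la$.

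The function $PU$ is bounded in $\jz^{-2}H^2$. Since $SQ=0$ when $\eta=0$, the function $SU$ is $O(N)$ in $\jz^2H^2$. Thus $\|\overline{PU}\,S^2U\|_{H^2}\le CN$. Next, $H^2\cdot H^1\subset H^1$, so multiplication by $\nabla\cdot w$ maps $H^2$ to $H^{-1}$ with norm $O(\|w\|)$. Hence $\dot\Omega=O(\|w\|)$, and by (\ref{contour}) the operators $\dot P$ and $\dot S$ map $L^2$ to $H^1$ with norm $O(\|w\|)$. These bounds and $\|\eta+\varrho\|\le CN$ give both estimates for $\mathcal M$.
\end{proof}

\begin{theorem}\label{rate}
For each $\vartheta\in(0,1)$ there is $\alpha>0$ with the following property. Suppose that a solution of (\ref{zak})--(\ref{ini}) has data in $X$ with $\|u_0\|^2<M+\alpha$ and blows up at $T<\infty$. Then there are $g\in(0,\|u_0\|^2-M]$ and $x_*\in\R^2$ such that, for all $t$ near $T$, the three numbers
\[
\sqrt{\frac{2g}{\mu M}}\,(T-t)\|\nabla u(t)\|,\qquad
\sqrt{\frac{g}{\mu M}}\,(T-t)\|n(t)\|,\qquad
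\frac{T-t}{\sqrt\mu}\,\|v(t)\|
\]
lie in $[1-\vartheta,1+\vartheta]$. Moreover, for every $R>0$,
\[
\liminf_{t\to T}\int_{|x-x_*|<R}|u(x,t)|^2dx\ge M+g .
\]
\end{theorem}
\begin{proof}
By (\ref{limits}) we may assume that the solution lies in $\mathcal T_\delta$, $\la\le\delta$ and $Y>0$. Put
\[
\mathcal G=\mathcal M-M+2(1+|E|)\la^2 .
\]
We have $p\le C(\|\nabla\zeta\|+\|\eta\|+|q|)$. So Lemmas \ref{gap}, \ref{hessian} and \ref{adiabatic} show that $\mathcal G$ is comparable to $N^2+(1+|E|)\la^2$, with absolute constants. In particular $\mathcal G>0$. Moreover,
\[
|\mathcal G_t|\le CN^2+C(1+|E|)\la N\le C(1+|E|)\mathcal G .
\]
Thus $\log\mathcal G$ is Lipschitz, and $\mathcal G$ has a limit $g>0$ as $t\to T$. Consequently $m\to M+g\le\|u_0\|^2$, and $cg\le N^2\le Cg$ near $T$.

By (\ref{mod}), $y(t)$ has a limit $x_*$. The normalized ground state of $-\Delta+n$ tends to zero in $L^2(|x-x_*|>R)$. The last assertion therefore follows from $m\to M+g$ and the Cauchy--Schwarz inequality.

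For $t$ near $T$, (\ref{mass}) and (\ref{mod}) give
\begin{equation}\label{balance}
\|w\|^2=\mu\la_t^2+\|\tilde w\|^2+O(\delta g),\qquad
-C\delta g\le g-\tfrac12\|w\|^2\le Cp^2+C\delta g .
\end{equation}
Let $\beta=\la Y/\mu>0$. By (\ref{Yform}), $\beta=-\la_t+O_\sigma(\delta\sqrt g)$. We take $\delta$ so small that $C_\sigma\delta\le\sigma^2$. Then (\ref{fine}) and (\ref{balance}) yield
\begin{align*}
\mu\la\beta_t=Y_s+\mu\la_t\beta
&\ge\|\tilde w\|^2+\tfrac\sigma8p^2-C\sigma\sqrt g\,\|\tilde w\|-C\sigma^2g\\
&\ge\tfrac12\|\tilde w\|^2+\tfrac\sigma8p^2-C\sigma^2g
\;\ge\;c\sigma\big(g-\tfrac\mu2\beta^2-C_3\sigma g\big),
\end{align*}
where $C_3$ is an absolute constant.

Since $\la\le C(T-t)$, the new time $\int dt/\la$ tends to infinity as $t\to T$. In this time variable, $\beta$ increases at no less than a fixed positive rate whenever $\frac\mu2\beta^2\le(1-2C_3\sigma)g$. Hence $\frac\mu2\beta^2\ge(1-2C_3\sigma)g$ for all $t$ near $T$. Together with (\ref{balance}), this gives
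\[
-\la_t=(1+O(\sigma))\sqrt{2g/\mu},\qquad\|w\|=(1+O(\sigma))\sqrt{2g}.
\]
Integrating from $t$ to $T$, we get $\la=(1+O(\sigma))\sqrt{2g/\mu}\,(T-t)$. Finally,
\[
\la\|\nabla u\|=\sqrt M+O(\delta),\qquad\la\|n\|=\sqrt{2M}+O(\delta),\qquad\la\|v\|=\|w\| .
\]
The theorem follows on choosing $\sigma$ small in terms of $\vartheta$.
\end{proof}

\begin{remark}
The assumption that $v_0$ is curl-free costs nothing. A divergence-free part of $v$ is constant in time, does not affect $u$ or $n$, and adds a nonnegative constant to $E$. So Theorems \ref{negative}, \ref{open} and \ref{rate} hold for all data in $H^1\times L^2\times L^2$ with $\|u_0\|^2<M+\alpha$.
\end{remark}

\end{document}
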